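\documentclass[11pt,reqno]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \endproof {{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}
\def \R {\mathbb{R}}
\def \C {\mathbb{C}}
\def \F {\mathbb{F}}
\def \E {\mathbb{E}}
\def \P {\mathbb{P}}
\def \e {\varepsilon}
\def \d {\delta}
\def \l {\lambda}
\def \s {\sigma}
\def \k {\kappa}
\def \< {\langle}
\def \> {\rangle}
\def \J {\mathbf{J}}
\def \tB {\widetilde{B}}
\def \HS {{\rm HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Frame expansions with erasures: reconstruction from
       exactly $n$ random coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
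\maketitle

\begin{abstract}
A source in $\R^n$, expanded in a uniform tight frame, can be recovered
from $O(n\log n)$ randomly chosen coefficients, and some frames need the
logarithm. No frame can do with fewer than $n$. We prove that exactly $n$
random coefficients suffice for every uniform tight frame whose coherence is
near the Welch bound and whose matrix of squared inner products has a
spectral gap. Moreover, the smallest singular values of the resulting
$n\times n$ system have the same limit law as those of a Gaussian matrix.
The frame is deterministic, and the only randomness is the pattern of losses.
The result covers all nontrivial real equiangular tight frames, unions of real
mutually unbiased bases, and spikes and sines. It also shows that a random
square submatrix of any Hadamard matrix, or of the discrete Fourier matrix,
is invertible with probability tending to one and obeys Edelman's law.
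The proof compares Gaussian elimination with random pivots to the successive
choice of Haar distributed hyperplanes.
\end{abstract}

\section{Introduction}

A redundant frame protects a signal against the loss of packets. In the
scheme of Goyal, Kova\v{c}evi\'c and Kelner \cite{GKK}, the sender expands
a source $x\in\F^n$, where $\F=\R$ or $\C$, in a frame $(x_i)_{i=1}^m$ and
transmits each coefficient $\< x,x_i\> $ separately. The receiver gets the
coefficients indexed by a random set $S$ and has to recover $x$ from them.
Throughout, the frame is {\em uniform and tight}: the $x_i$ are unit vectors
and $\sum_i|\< x,x_i\> |^2=\frac mn\|x\|^2$ for all $x$.

Building on Rudelson's theorem \cite{R}, Vershynin \cite{V} showed that
$O(n\log n)$ random coefficients are enough for every such frame. This is
sharp for an orthonormal basis repeated many times. At the other extreme,
$n$ coefficients are always necessary. They are also sufficient if the frame
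itself is drawn at random, because the receiver then has to invert an
essentially Gaussian square matrix, whose smallest singular value is known
from the work of Edelman \cite{E}. The frames used in practice are neither
repeated nor random, which raises the following question.

\begin{quote}
{\em Can a fixed, structured frame be inverted from the first $n$
coefficients that happen to arrive? If so, how much does the inversion
amplify noise?}
\end{quote}

We answer it in terms of two $m\times m$ matrices with zero diagonal,
$$
B_{il}=\frac{n}{m-n}\,|\< x_l,x_i\> |^2,\qquad
\tB_{il}=\frac{n}{m-n}\,\< x_l,x_i\> ^2\qquad(i\ne l).
$$
Tightness makes $B$ doubly stochastic. In particular its largest entry is at
least $1/(m-1)$, which is the Welch bound \cite{W}. Call a sequence of uniform
tight frames, with $m\to\infty$, {\em admissible} if
\begin{itemize}
\item[(A1)] $\min(n,m-n)\ge m^c$ for some fixed $c>0$;
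\item[(A2)] the entries of $B$ are at most $m^{-1+o(1)}$;
\item[(A3)] the second largest eigenvalue of $B$ is at most $1-m^{-o(1)}$,
and if $\F=\C$, so is the largest eigenvalue of $\tB$.
\end{itemize}
Let $A_S$ denote the matrix of the map $x\mapsto(\< x,x_i\> )_{i\in S}$.

\begin{theorem}\label{main}
Consider an admissible sequence of frames, and let $S$ be a uniformly random
set of exactly $n$ indices. Then $A_S$ is invertible with probability tending
to one, and for every $t\ge0$
\begin{equation}\label{law}
\P\Big\{n\sqrt{1-n/m}\;s_{\min}(A_S)\ge t\Big\}\longrightarrow
\begin{cases} e^{-t^2/2-t}, & \F=\R,\\ e^{-t^2}, & \F=\C.\end{cases}
\end{equation}
\end{theorem}

Thus no coefficient beyond the $n$-th is needed. The reconstruction
$A_S^{-1}$ is linear, works for all sources at once, and has norm of order
$n\sqrt{1-n/m}$. The limits in \eqref{law} are those of the Gaussian
ensembles, so the structure of the frame leaves no trace in them.

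The hypotheses can be read off the Gram matrix. They hold for every real
equiangular tight frame with $2\le n\le m-2$, for every union of two or more
real mutually unbiased bases, for the complex Paley frames, and for the union
of the standard and Fourier bases of $\C^n$. Some condition like (A3) is
necessary. The orthogonal sum of two copies of an equiangular frame of
redundancy $2$ satisfies (A1) and (A2), but $S$ can give a basis only if it
splits evenly between the copies, which has probability $O(n^{-1/2})$. The
condition on $\tB$ keeps a complex frame away from real ones, which follow the
other law. We do not claim that (A2) is necessary, and we obtain no rate of
convergence in \eqref{law}.

\begin{corollary}\label{hadamard}
Let $H$ be any $m\times m$ real Hadamard matrix, or the Fourier matrix
$(e^{2\pi\mathrm{i}jk/m})_{j,k}$. Let $\min(n,m-n)\ge m^c$, and choose $n$ rows
and $n$ columns of $H$ independently and uniformly at random. As
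$m\to\infty$, the resulting submatrix $H'$ is invertible with probability
tending to one, and $\sqrt{n(1-n/m)}\,s_{\min}(H')$ has the real, respectively
complex, limit law in \eqref{law}.
\end{corollary}

For matrices with independent entries, the order of the smallest singular
value was found by Rudelson and Vershynin \cite{RV}, and Tao and Vu \cite{TV}
proved that Edelman's law is universal. These arguments use the independence
of the entries within a row, which is absent here. For structured frames,
earlier work concerns either rectangular submatrices or the bulk of the
spectrum. Tropp \cite{T1} proved that random spikes and sines are well
conditioned when their number is a small multiple of $n$, and his experiments
point to $n$ as the true threshold. Recent results on subsampled unitary
matrices in the setting of sparse recovery are in \cite{BIK} and \cite{CZ}.
The limiting distribution of singular values was found for Fourier
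submatrices by Farrell \cite{Fa}; see also \cite{AF}. Haikin, Zamir and
Gavish \cite{HZG} observed numerically that random subsets of many
deterministic frames share this distribution, and proofs were given in
\cite{MMP} and \cite{K}. Such theorems show that $n$ random frame vectors have
rank $n-o(n)$, but they cannot see an individual singular value. We are not
aware of an earlier proof even of the invertibility statement in Theorem
\ref{main}, apart from frames in which every $n$ vectors are independent for
algebraic reasons.

In the proof we receive the coefficients one at a time and follow the space
of sources that are still invisible to the receiver. Its orthogonal projection
evolves by Gaussian elimination with a uniformly random pivot, a process also
studied in numerical linear algebra \cite{CETW}. The eigenvalues of $B$
approximately obey the equation $\l'=\l^2-\l$, so any initial gap grows. As a
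result the fourth order frame potential is driven to its Welch bound. From
then on, polynomials of bounded degree can hardly tell the next pivot from a
Haar distributed direction. This makes the last few steps exactly Gaussian in
the limit. Following a matrix along a flow by martingale estimates is familiar
from local laws, see \cite{SW}. The final passage from a block of bounded size
to the whole inverse uses the sampling idea of Tao and Vu \cite{TV}.

Section \ref{s:frames} states a precise form of Theorem \ref{main} and a
theorem on null vectors, and verifies the examples. Section \ref{s:pivots}
analyzes the elimination process. The two theorems are proved in Sections
\ref{s:null} and \ref{s:proof}.

\section{Frames as subspaces and their random parts}\label{s:frames}

All statements below concern sufficiently large $m$. The constants in
$\lesssim$ and $O(\cdot)$ do not depend on $m$. A standard Gaussian $\xi\in\F$
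has $\E|\xi|^2=1$, and we put $c_s=\E|\xi|^{2s}$. Thus $c_2=3$ in the real case
and $c_2=2$ in the complex case. Let $G_r$ be an $r\times r$ matrix of
independent standard Gaussians.

Fix $\ell\ge1$. For an invertible matrix $A$ with singular values
$s_1\le s_2\le\cdots$, put
$$
\Lambda(A)=\big(s_1^{-2},\ldots,s_\ell^{-2},\|A^{-1}\|_\HS^2\big).
$$
The last entry is the mean squared reconstruction error under white noise of
unit variance.

\begin{theorem}\label{main full}
In the setting of Theorem \ref{main}, $A_S$ is invertible with probability
tending to one. The random vectors $\Lambda(n\sqrt{1-n/m}\,A_S)$ as
$m\to\infty$, and $\Lambda(\sqrt r\,G_r)$ as $r\to\infty$, converge in
distribution to the same limit.
\end{theorem}

Edelman \cite{E} proved that $\P\{\sqrt r\,s_{\min}(G_r)\ge t\}$ tends to the
right side of \eqref{law}. So Theorem \ref{main} follows.

Put $N=m-n$ and $\k_0=nN/m\ge m^c/2$. The map
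$x\mapsto\sqrt{n/m}\,(\< x,x_i\> )_{i=1}^m$ is an isometry of $\F^n$ onto a
subspace $X\subset\F^m$. The orthogonal projection onto $X$ has entries
$\frac nm\< x_l,x_i\> $. We call $X$ admissible if the frame is. The projection
onto $X^\perp$ has constant diagonal and the opposite off-diagonal entries, so
it leads to the same $B$, $\tB$ and $\k_0$. Hence {\em $X^\perp$ is admissible
as well}, with $n$ and $N$ interchanged. Let
$$
X_S=\{y\in X:\ y_i=0\text{ for all }i\in S\}.
$$
The main step is to show that all vectors of $X_S$ look Gaussian once $|S|$ is
close to $n$.

\begin{theorem}\label{null}
Let $X$ be admissible. There is an integer $D=m^{o(1)}$, tending to infinity
and the same for $X$ and $X^\perp$, such that a uniformly random set $S$ of
size $n-D$ has the following properties.

(i) With probability at least $1-m^{-10}$, $\dim X_S=D$ and
$\|y\|_\infty^2\le 2D/N$ for all unit vectors $y\in X_S$.

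(ii) For every fixed integer $s\ge1$, with probability at least
$1-\k_0^{-1/30}$,
$$
\Big|N^{s-1}\sum_{i=1}^m|y_i|^{2s}-c_s\Big|\le\k_0^{-1/30}
\quad\text{for all unit vectors }y\in X_S.
$$
\end{theorem}

Since $X_S$ shrinks when $S$ grows, the inequalities in (i) and (ii) also hold
for uniformly random sets of any larger size.

\paragraph{Examples}
Let $\J$ denote the matrix of ones. For an equiangular tight frame,
$B=(\J-I)/(m-1)$, which gives (A2) and the first part of (A3). If it is real
and $n,N\ge2$, Gerzon's bound for $X$ and $X^\perp$ gives $m\le\min(n,N)^2$
(see \cite{SH}), hence (A1). The Paley frame, with $m\equiv3\pmod4$ prime, is
equiangular with inner products $(-1\pm\mathrm{i}\sqrt m)/(m-1)$. So
$\|\tB+B\|=O(m^{-1/2})$ and the largest eigenvalue of $\tB$ is $o(1)$.
For $k\ge2$ mutually unbiased bases we have $k\le n+1$, the entries of $B$ are
at most $2/m$, and its eigenvalues are $1$, $0$ and $-1/(k-1)$. For the
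standard and Fourier bases, in addition, $\|\tB\|\le\sqrt{2/n}$.

\medskip
\noindent{\bf Proof of Corollary \ref{hadamard}.}
Complementary square blocks of a unitary matrix have the same smallest
singular value, so we may assume $n\le m/2$. Let $\Omega$ be the set of chosen
columns. The rows of $H$, restricted to $\Omega$ and divided by $\sqrt n$, form
a uniform tight frame. It suffices to check (A2) and (A3) for this frame with
probability $1-o(1)$, and then to condition on $\Omega$.

Let $\Gamma=\sum_{\omega\in\Omega}h_\omega h_\omega^*$, where $h_\omega$ are the
columns of $H$. Then $\|\Gamma\|=m$. Off the diagonal,
$B_{il}=|\Gamma_{il}|^2/(nN)$ and, up to transposition,
$\tB_{il}=\Gamma_{il}^2/(nN)$. Hoeffding's inequality for sampling without
replacement \cite{Ho} gives $\max_{i\ne l}|\Gamma_{il}|\le\sqrt n\log m$ with
probability $1-o(1)$, which is (A2).

Entrywise multiplication by $h_\omega h_\omega^*$ preserves the operator norm.
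Therefore exchanging one element of $\Omega$ changes $B$ and $\tB$ by at most
$4m/(nN)\le8/n$ in norm. The same bound holds for the increments of the Doob
martingales that reveal $\Omega$ element by element. By the matrix Azuma
inequality \cite[Theorem 7.1]{T2}, $B$ and $\tB$ are within $n^{-1/2}\log m$ of
their means with probability $1-o(1)$. Finally, $\E B=(\J-I)/(m-1)$. For the
Fourier matrix, $\E\tB_{il}$ has modulus $1/(m-1)$ if $2(i-l)\equiv0\pmod m$ and
$i\neq l$, and vanishes otherwise. This gives (A3).
\endproof

\section{Elimination with random pivots}\label{s:pivots}

Order the indices uniformly at random, and let $X_t=X_{S_t}$, where $S_t$
consists of the first $t$ of them. Let $U$ be the complement of $S_t$, and let
$Q$ be the orthogonal projection onto $X_t$, viewed as a $U\times U$ matrix.
The next index $j$ is uniform in $U$. If $Q_{jj}>0$, the next projection is
$$
Q'=Q-\frac{Qe_je_j^*Q}{Q_{jj}}.
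$$
We follow the process only while the pivots $Q_{jj}$ are positive. Then
$\dim X_t=d:=n-t$ and $|U|=M:=N+d$. Put
$$
\rho=\frac dM,\qquad a=1-\rho,\qquad\s=\rho a,\qquad\k=M\s,\qquad h=\frac ad.
$$
These quantities are deterministic, and we give them the index $t$ when
needed. Note that $1/d=a/\k$, $1/d^2=h/\k$ and $\k\ge\min(d,N)/2$. Since
$\k'=\k(1-hM/(M-1))$, we have for every fixed $b>0$
\begin{equation}\label{sums}
\sum_{s<t}h_s\k_s^{-b}\lesssim\k_t^{-b},\qquad
\exp\Big(-\sum_{s\le s'<t}h_{s'}\Big)\lesssim\frac{\k_t}{\k_s},\qquad
\sum_s\frac1{d_s}\lesssim\log m.
\end{equation}

Define numbers $u_i$ and a Hermitian matrix $R$ with zero diagonal by
$$
Q_{ii}=\rho+\s u_i,\qquad Q_{il}=\s R_{il}\quad(i\ne l),
$$
and let
$$
B_{il}=\s|R_{il}|^2,\qquad\tB_{il}=\s R_{il}^2,\qquad
F_i=M\sum_lB_{il}^2=M\s^2\sum_l|R_{il}|^4.
$$
At time $0$ we have $u=0$, and $B$, $\tB$ are the matrices of the introduction.
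At all times $\sum_iu_i=0$ and $\|\s R\|\le1$. The identity $Q^2=Q$ reads
\begin{equation}\label{ward}
\sum_lB_{il}=1+(a-\rho)u_i-\s u_i^2,\qquad
\s(R^2)_{il}=(a-\rho-\s u_i-\s u_l)R_{il}\quad(i\ne l).
\end{equation}
The letter $C$ will stand for $B-\J/M$ and, in the complex case, also for
$\tB$. Every statement about $C$ applies to both choices. We extend $C$ by
zeros to an $m\times m$ matrix. It always has a nonnegative eigenvalue.

Choose $K=m^{o(1)}$ so that $K\ge\log m$, the entries in (A2) are at most
$K/m$, and the eigenvalues in (A3) are at most $1-1/K$. Put
$$
L=K^{20},\qquad q=L^{11},\qquad D=\lceil L^{b_0}\rceil,
$$
where $b_0$ is a sufficiently large absolute constant. The notation
$O^*(\cdot)$ hides a factor $L^b$, with $b$ absolute and independent of $b_0$.
We consider only $d\ge D$, so that $O^*(\k^{-1/2})$ is smaller than any fixed
power of $1/L$ that we need.

Define a deterministic barrier by
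$$
\l_0=1-\frac1{2K},\qquad
\l_{t+1}=\max\Big(L^{-10},\ \l_t-\tfrac12h_t\l_t(1-\l_t)\Big).
$$
Until it reaches $L^{-10}$, each step multiplies $1-\l$ by $1+h\l/2$, and
multiplies $\l/(1-\l)$ by at most $1-h/2+h^2$. Hence, by \eqref{sums},
\begin{equation}\label{barrier}
\exp\Big(\sum_th_t\l_t\Big)\lesssim K^2,\qquad
\l_t\le\max\Big(L^{-10},\ O\big(K\sqrt{\k_t/\k_0}\big)\Big).
\end{equation}
Call the state at time $t$ {\em good} if for all $i,l\in U$
$$
|u_i|\le\e:=\frac{L^2}{\sqrt\k},\qquad|R_{il}|\le\mu:=\frac{L^3}{\sqrt\k},\qquad
F_i\le L,\qquad\tr e^{qC}\le e^{q\l}.
$$
The initial state is good. In a good state all pivots are positive, the rows
of $B$ sum to $1+O(\e)$, $\|C\|\le3$, and the eigenvalues of $C$ are at most
$\l$.

\begin{proposition}\label{good}
With probability at least $1-m^{-10}$, all states with $d\ge D$ are good, and
those with $D\le d\le\k_0^{1/4}$ satisfy in addition $\max_iF_i\le c_2+L^{-9}$.
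\end{proposition}

We first compute the effect of one step. Let $\E_j$ be the expectation over
the next index. The increment $\Delta$ of a quantity attached to $i$, or to
$i$ and $l$, is defined to be zero when $j$ is one of these indices.

\begin{lemma}\label{step}
In a good state the following hold.

(a) $\E_j\Delta u_i=h(Bu)_i+O(h\e^2)$.

(b) $|\E_j\Delta R_{il}|\lesssim h\e+\mu\e/d$.

\noindent Both of these increments are $O^*(1/\k)$ and have second moment
$O(hL/\k)$.

(c) $\E_j\Delta F_i\le-2h(F_i-c_2)+6h\l F_i+O^*(\k^{-1/2}/d)$. This increment is
$O^*(\k^{-1/2})$ and has second moment $O^*(h/\k)$.

(d) $\E_j\tr e^{qC'}=\big(1+O^*(\k^{-1/2}/d)\big)\tr e^{qC}
+qh\tr\big[(C^2-C)e^{qC}\big]$.
\end{lemma}

\proof
Put $w_j=1-\rho/Q_{jj}=au_j+O(a^2\e^2)$, $W={\rm diag}(w_j)$ and
$\alpha_j=a(1-w_j)$. Also put
$$
\theta=\s/\s'=1+(a-\rho)/d+O(d^{-2}),\qquad\text{where }(a-\rho)/d=h-1/M.
$$
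For distinct $i,l,j$ the elimination step is
\begin{equation}\label{update}
u_i'=\theta\Big(u_i+\frac1{\rho(M-1)}-\alpha_j|R_{ij}|^2\Big),\qquad
R_{il}'=\theta\big(R_{il}-\alpha_jR_{ij}R_{jl}\big).
\end{equation}
Both increments are $O(a\mu^2)=O^*(1/d)$. By the Cauchy--Schwarz inequality,
$\E_j|R_{ij}|^2|R_{jl}|^2\le L/\k^2$, also when $i=l$. So their second moments
are $O(d^{-2}+a^2L/\k^2)=O(hL/\k)$.

(a) Since $a/M=\s/d$,
$$
\E_j\Delta u_i=(\theta-1)\Big(1-\frac1M\Big)u_i
+\frac\theta d\Big(1-\sum_jB_{ij}+(Bw)_i\Big).
$$
Insert \eqref{ward}. The multiples of $u_i$ cancel up to
$O(\e/d^2)=O(h\e^2)$, and (a) remains.

(b) Write $\d_{il}=\Delta R_{il}$ and $Z_{il}=\E_j\d_{il}$. The same
cancellation, now from the second identity in \eqref{ward}, gives
$$
Z_{il}=\frac\theta d\,\s(RWR)_{il}+O(\e/d)|R_{il}|.
$$
By the Cauchy--Schwarz inequality, $|\s(RWR)_{il}|\lesssim a\e$. This proves (b).

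We record two more estimates. From $\|\s R\|\le1$ we get
$\s\sum_l|Z_{il}|^2\lesssim\e^2/d^2$, and so
\begin{equation}\label{first}
\s\sum_l|R_{il}||Z_{il}|\lesssim\e/d.
\end{equation}
Next, square the relation $\theta\alpha_jR_{ij}R_{jl}=(\theta-1)R_{il}-\d_{il}$ and
average over $j\ne i,l$. By \eqref{first}, for $i\ne l$,
\begin{equation}\label{second}
\s\,\E_j|\d_{il}|^2=h(B^2)_{il}+{\rm err}_{il},\qquad
\s\,\E_j\d_{il}^2=h(\tB^2)_{il}+{\rm err}'_{il},
\end{equation}
where the errors in each row have absolute sum $O(\e/d)$.

(c) The prefactor $M\s^2$ in $F_i$ is multiplied by $1-2h+1/M+O(d^{-2})$.
Removing the term $l=j$ contributes $-F_i/M$ on average. In the other terms
we expand, dropping the indices,
$$
|R+\d|^4-|R|^4=4|R|^2\re(\overline R\d)+4|R|^2|\d|^2+2\re(\overline R^2\d^2)
+O(|R||\d|^3+|\d|^4).
$$
After averaging, summing over $l$ and multiplying by $M\s^2$, the linear term
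is $O(\k\mu^2\e/d)$ by \eqref{first}. The last term is $O(\k\mu^3/d)$ by
\eqref{second}. Applying \eqref{second} to the quadratic terms, we obtain
$$
\E_j\Delta F_i=-2hF_i+hM\big(4(B^3)_{ii}+2(\tB^3)_{ii}\big)+O^*(\k^{-1/2}/d).
$$
Now $M(B^3)_{ii}=M\< BBe_i,Be_i\> \le1+O(\e)+\l F_i$. In the real case
$\tB=B$, and in the complex case $M(\tB^3)_{ii}\le\l F_i$. This gives the bound
on the mean.

For a given $j\ne i$ we have $\s\sum_l|\d_{il}|^2\lesssim a^2\mu^2$. So all
contributions to $\Delta F_i$ are $O^*(1/d)$, except a part of the linear term
which is at most a constant times
$$
a\k\,|R_{ij}|\,|(\s Rz)_j|,\qquad\text{where }z_l=|R_{li}|^2R_{li}.
$$
Here $|(\s Rz)_j|\lesssim\mu^2$ and
$\E_j|(\s Rz)_j|^2\le\|z\|^2/M\lesssim\mu^4/\k$. Thus this part is
$O(\k\mu^3)$ and has second moment $O(a^2\k\mu^6)=O^*(h/\k)$.

(d) Let $\Pi=I-e_je_j^*$ and write $C'=\Pi C\Pi+V$. The rows of $C$ have squared
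norm $O(L/M)$, so $\|\Pi C\Pi-C\|=O^*(\k^{-1/2})$.

We claim that
\begin{equation}\label{V}
\|V\|=O^*(1/d),\qquad\big\|\E_jV-hC^2+(h-1/M)C\big\|\lesssim\e/d.
\end{equation}
By \eqref{update},
$\tB'_{il}=\theta\big(\tB_{il}-2\alpha_j\s R_{il}R_{ij}R_{jl}
+\alpha_j^2\s R_{ij}^2R_{jl}^2\big)$.
The middle term is $\s R$ multiplied on both sides by diagonal matrices, and
has norm $O(a\mu^2)$. The last term is a rank one matrix of norm
$O(a^2\mu^2)$ with its diagonal removed. The same argument applies to $B'$,
with $\overline R$ in place of $R$ and real parts taken in the middle term.
The change of $\J/M$ has norm $O(1/M)$. This proves the first claim.

For the second, average $B'_{il}=(\s/\theta)|R_{il}+\d_{il}|^2$ and use
\eqref{first} and \eqref{second}. The mean increment of $B$ is
$hB^2-(h-1/M)B$, up to a Hermitian matrix with absolute row sums $O(\e/d)$.
The diagonal of $hB^2$ is absorbed in this error. The same holds for $\tB$.
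For $C=B-\J/M$, note also that $\|B^2-C^2-\J/M\|\lesssim\e$, and that the mean
increment of $\J/M$ is $\J/M^2$ up to $O(M^{-2})$ in norm. The multiples of
$\J$ then cancel, and \eqref{V} follows.

By Duhamel's formula and H\"older's inequality, the second derivative of
$\tr e^{qY}$ in Hermitian directions $V_1,V_2$ is at most
$q^2\|V_1\|\|V_2\|\tr e^{qY}$. Also $\tr e^{q(C+V_1)}\le e^{q\|V_1\|}\tr e^{qC}$.
Therefore
\begin{equation}\label{taylor}
\tr e^{qC'}=\tr e^{q\Pi C\Pi}+q\tr(Ve^{qC})+O^*(\k^{-1/2}/d)\tr e^{qC}.
\end{equation}
It remains to compute the effect of $\Pi$. We have
$\tr e^{q\Pi C\Pi}=\tr e^{qC-qCe_je_j^*}$. The $k$-th term of the Dyson series
for this trace is $(-q)^k/k!$ times an average of products
$\prod_{p=1}^k(Ce^{qt_pC})_{jj}$, with $t_p\ge0$ and $\sum t_p=1$. Let $\l^*\ge0$
be the largest eigenvalue of $C$. Since $|e^x-1|\le|x|\max(1,e^x)$, the
spectral theorem gives for $0\le t\le1$
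$$
|(Ce^{qtC})_{jj}|\le|C_{jj}|+qe^{qt\l^*}(C^2)_{jj}=O^*(1/M)\,e^{qt\l^*}.
$$
So the terms with $k\ge2$ sum to $O^*(M^{-2})\tr e^{qC}$, and
$$
\E_j\tr e^{q\Pi C\Pi}=\big(1+O^*(M^{-2})\big)\tr e^{qC}-\frac qM\tr(Ce^{qC}).
$$
Together with \eqref{V} and \eqref{taylor} this is (d).
\endproof

\noindent{\bf Proof of Proposition \ref{good}.}
Stop the process at the first time $\tau$ when the state is not good or $d=D$.
We show that, outside an event of probability $m^{-10}$, the state is good at
every time $t\le\tau$.

We use Freedman's inequality \cite{Fr} in the following form. A martingale
starting at zero, with increments at most $b$ and total conditional variance
at most $v$, stays $O(\sqrt v\log m+b\log^2m)$ except with probability
$O(e^{-\log^2m})$. We apply it to the martingale parts of $u_i$, $R_{il}$ and
$F_i$, for all $i,l$ and all deterministic horizons $t$. By Lemma \ref{step} and
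\eqref{sums}, we may assume that up to time $t$ these martingales are
\begin{equation}\label{noise}
O\big(K\sqrt{L/\k_t}\big)\ \text{ for $u_i$ and $R_{il}$},\qquad
O^*(\k_t^{-1/2})\ \text{ for $F_i$}.
\end{equation}

\paragraph{The spectral gap}
Let $\Phi=e^{-q\l}\tr e^{qC}$ and $\eta=\l(1-\l)/2\ge L^{-10}/4$. The barrier
drops by at most $h\eta$ in one step. So Lemma \ref{step}(d) gives
$$
\E_j\Phi'\le\big(1+O^*(\k^{-1/2}/d)\big)\Phi
+qh\sum_x(x^2-x+\eta)e^{q(x-\l)},
$$
where $x$ runs over the eigenvalues of $C$, all of which lie in $[-3,\l]$.
If $x\ge\l-\eta$, then $x^2-x+\eta\le0$. The other eigenvalues contribute
$O(qme^{-L/4})$. Initially $\Phi\le me^{-q/(2K)}$, and the product of the
factors in front of $\Phi$ is bounded. Hence $\E\Phi_\tau\le e^{-L/5}$, and
$\Phi_\tau\le1$ except with probability $e^{-L/5}$.

\paragraph{The fourth moments}
Fix $t\le\tau$ and $i\in U_t$. Let $Y_s$ be the martingale part of $F_i$ plus
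the accumulated error terms of Lemma \ref{step}(c). Then $|Y_s|\le L^{-10}$
for $s\le t$, by \eqref{noise} and \eqref{sums}. The sequence
$f_s=F_i(s)-c_2-Y_s$ satisfies $f_0\le K$ and
$$
f_{s+1}\le(1-2h_s+6h_s\l_s)f_s+O(h_s\l_s).
$$
By \eqref{sums} and \eqref{barrier}, the product of the coefficients from time
$s$ to time $t$ is $O(K^{12}(\k_t/\k_s)^2)$. Summing the recursion with the same
two estimates yields
$$
F_i(t)\le c_2+O(K^{13})\big(\sqrt{\k_t/\k_0}+L^{-10}\big).
$$
This is at most $L$. It is at most $c_2+L^{-9}$ when $d_t\le\k_0^{1/4}$.

\paragraph{The diagonal}
Let $Y$ now be the vector of martingale parts of $u$. Since $\sum u_i=0$, we
have $Bu=Cu$ with $C=B-\J/M$. By Lemma \ref{step}(a), the next value of $u-Y$
is the restriction to $U\setminus\{j\}$ of
$$
(I+hC)(u-Y)+hCY+O(h\e^2),
$$
with an entrywise error term. We have $\|I+hC\|\le1+h\l$. So \eqref{barrier} and
\eqref{noise} give
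$$
\|u(t)-Y(t)\|\lesssim K^3\sqrt L\sum_{s<t}h_s\sqrt{M_s/\k_s}
=K^3\sqrt L\sum_{s<t}\frac{\sqrt N}{d_s^{3/2}}
\lesssim K^3\sqrt{LM_t/\k_t}.
$$
The same bound follows for $\|u(t)\|$. In a good state, therefore,
$|(Bu)_i|\le\sqrt{L/M}\,\|u\|\lesssim K^3L/\sqrt\k$. Summing Lemma
\ref{step}(a) once more, now for a single coordinate, we get
$|u_i(t)|\lesssim K^3L/\sqrt{\k_t}$, which is less than $\e_t$.

\paragraph{The off-diagonal entries}
Initially $|R_{il}|\le\sqrt{K/\k_0}$. By Lemma \ref{step}(b) and \eqref{sums},
the accumulated drift is $O(\e_t)$. With \eqref{noise} this gives
$|R_{il}(t)|\lesssim\e_t$, which is less than $\mu_t$.

Thus the state at time $\tau$ is good, and so $d_\tau=D$.
\endproof

\section{Proof of Theorem \ref{null}}\label{s:null}

Part (i) follows from Proposition \ref{good}, because $|y_i|^2\le Q_{ii}$ for
unit vectors $y\in X_t$.

For part (ii), call a state {\em late} if it is good, $D\le d\le\k_0^{1/4}$ and
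$\max_iF_i\le c_2+L^{-9}$. In a late state $M\ge d^4$, and $\l=L^{-10}$ by
\eqref{barrier}. The next subspace is $X_t\cap v_j^\perp$, where
$v_j=Qe_j/\sqrt{Q_{jj}}$ is a unit vector of $X_t$. We compare $v_j$ with a Haar
distributed unit vector $v$ of $X_t$.

\paragraph{The pivot directions form an approximate design}
Regard $X_t$ as a real Euclidean space, and let $P_v$ be the orthogonal
projection onto $\F v$. With $\beta=\dim_\R\F$, we have
$\tr(P_vP_{v'})=\beta|\< v,v'\> |^2$. We claim that in a late state, for every
fixed $k\ge1$,
\begin{equation}\label{design}
\big\|\E_jP_{v_j}^{\otimes k}-\E_vP_v^{\otimes k}\big\|_\HS\lesssim\frac{L^{-3}}d.
\end{equation}
By invariance of the Haar measure, the square of the left side is $\beta^k$
times
\begin{equation}\label{potential}
\frac1{M^2}\sum_{i,l\in U}|\< v_i,v_l\> |^{2k}-\E_{v,v'}|\< v,v'\> |^{2k}.
\end{equation}
For $i\ne l$ we have $|\< v_i,v_l\> |^2=(1+O(\e))a^2|R_{il}|^2$. If $k=2$, the
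first term of \eqref{potential} is therefore at most
$1/M+(c_2+O(L^{-9}))/d^2$, and the second is $(c_2+O(1/d))/d^2$. If $k\ge3$, the
first term alone is $O(1/M+\mu^2/d^2)$. If $k=1$, then \eqref{potential} is the
squared Hilbert--Schmidt norm of $\E_jv_jv_j^*-Q/d=-QWQ/d$. Since
$\sum w_i=O(M\e^2)$,
$$
\|QWQ\|_\HS^2=\s\< Bw,w\> +\sum_iw_i^2Q_{ii}^2
\lesssim\k\e^2(\l+\e^2)+\rho d\e^2\lesssim L^{-6}.
$$
This proves \eqref{design} in all cases.

\paragraph{Nonnegative polynomials}
Let $p\ge0$ be a homogeneous real polynomial of bounded degree on $X_t$. For a
subspace $Y$, let $p[Y]$ denote its mean over the unit sphere of $Y$. We show
that in a late state
\begin{equation}\label{haar}
\E_j\,p[X_{t+1}]\le\big(1+O(L^{-3}/d)\big)\,p[X_t],
\end{equation}
with a constant that depends only on the degree.

Let $g$ and $g_v$ be standard Gaussian vectors in $X_t$ and $X_t\cap v^\perp$.
The vector $g$ is obtained from $g_v$ by running the heat flow along $\F v$.
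On polynomials this flow can be inverted, which gives the finite expansion
$$
\E\,p(g_v)=\sum_{k\ge0}\frac{(-1)^k}{(2\beta)^kk!}\,
\big\< \E\nabla^{2k}p(g),\,P_v^{\otimes k}\big\> .
$$
The tensors $\E\nabla^{2k}p(g)$ are multiples of the Hermite coefficients of
$p$, so their Hilbert--Schmidt norms are $O((\E p(g)^2)^{1/2})$. All moments of a
Gaussian polynomial of bounded degree are equivalent, with constants
independent of the dimension \cite[Chapter 5]{J}. As $p\ge0$, these norms are
thus $O(\E p(g))$. By \eqref{design}, averaging $\E p(g_v)$ over $v=v_j$ and over
Haar distributed $v$ gives results that differ by $O(L^{-3}/d)\,\E p(g)$.
By homogeneity, Gaussian and spherical means differ by a factor that depends
only on the degree and the dimension. These factors are comparable in
dimensions $d$ and $d-1$. Finally, $\E_v\,p[X_t\cap v^\perp]=p[X_t]$. This
proves \eqref{haar}.

\paragraph{From a mean to all vectors}
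Condition on a late state at the time $t_1$ when
$d=d_1:=\lfloor\k_0^{1/4}\rfloor$, and let $M_1=N+d_1$. On $X_{t_1}$ consider the
polynomials
$$
f(y)=M_1^{s-1}\sum_i|y_i|^{2s},\qquad p(y)=\big(f(y)-c_s\|y\|^{2s}\big)^2.
$$
The coordinates $g_i$, $i\in U$, of a standard Gaussian vector in $X_{t_1}$ have
variances $(1+O(\e))d_1/M_1$ and correlations $O(\mu)$. Hence
$$
\E f(g)=c_sd_1^s(1+O(\e)),\qquad
\E f(g)^2=c_s^2d_1^{2s}\big(1+O(\e+\mu^2+1/M_1)\big).
$$
Passing to spherical means, we get $p[X_{t_1}]\lesssim\e_{t_1}=\k_0^{-1/8+o(1)}$.

Now iterate \eqref{haar} down to dimension $D$. The factors have a bounded
product, since $L^{-3}\log m\le1$. Let $\mathcal E$ be the event that all
states from $t_1$ to $n-D$ are late. Then
$$
\E\big(p[X_{n-D}]\,\mathbf 1_{\mathcal E}\big)\le\k_0^{-1/8+o(1)}.
$$
The homogeneous real polynomials of degree $2s$ on $X_{n-D}$ form a rotation
invariant space of dimension at most $(2D)^{2s}=m^{o(1)}$. In such a space the
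squared maximum over the sphere is at most the dimension times the mean
square. Therefore
$$
\E\Big(\max_{y\in X_{n-D},\,\|y\|=1}|f(y)-c_s|^2\;\mathbf 1_{\mathcal E}\Big)
\le\k_0^{-1/8+o(1)}.
$$
Markov's inequality and Proposition \ref{good} give part (ii), because
$1/8>3/30$ and $M_1/N=1+O(\k_0^{-3/4})$.
\endproof

\section{Proof of Theorem \ref{main full}}\label{s:proof}

We keep the random ordering of the indices. Let $S=S_n$, fix a large integer
$r$, and let $T=S_n\setminus S_{n-r}$.

\paragraph{The last $r$ coefficients}
We first show that no pivot vanishes between the dimensions $D$ and $r$,
except with small probability. Put $\d=\k_0^{-1/30}$, and condition on the
conclusions of Theorem \ref{null} for $s\le4$. Suppose that $X_t$ has the
expected dimension $d=n-t\le D$. Apply Theorem \ref{null}(ii) to a standard
Gaussian vector $g$ in $X_t$ and take expectations. This gives
$$
\E_j(NQ_{jj})^s=(1+O(\d))\,\E\|g\|^{2s},\qquad s\le4.
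$$
So $\E_j(NQ_{jj}-d)^4\lesssim d^2+\d d^4$, and the next pivot vanishes with
probability $O(d^{-2}+\d)$. Summing over $r<d\le D$, we find that
$\dim X_{n-r}=r$ with probability $1-O(1/r)-o(1)$.

On this event identify $X_{n-r}$ with $\F^r$ isometrically, and consider
$$
V:X_{n-r}\to\F^T,\qquad Vy=\sqrt N\,(y_j)_{j\in T}.
$$
Given $S_{n-r}$, the rows of $V$ are a sample without replacement from the
$N+r$ vectors $\sqrt N\,Qe_j$. Multiply them by independent uniform unimodular
scalars, which does not change the singular values. Let $\nu$ be the
conditional law of one such row. By Theorem \ref{null}(ii), all moments of all
one-dimensional marginals of $\nu$ converge in probability to the Gaussian
ones. So $\nu$ converges weakly, in probability, to the standard Gaussian law
on $\F^r$. Sampling with and without replacement differ by $O(r^2/N)$ in total
variation. Hence the singular values of $V$ converge in distribution to those
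of $G_r$.

In particular $X_S=\{0\}$ with probability $1-O(1/r)-o(1)$. Since $r$ is
arbitrary, $A_S$ is invertible with probability $1-o(1)$. From now on we work
on this event. It implies $\dim X_{n-r}=r$ for every $r$.

\paragraph{No column dominates the inverse}
For $j\in S$ let $y^j\in X$ be the vector that equals $1$ at $j$ and vanishes
on $S\setminus\{j\}$. These are the columns of the inverse of the restriction
map $X\to\F^S$. Put
$$
\Sigma=\sum_{j\in S}y^j(y^j)^*,\qquad\Theta=\tr\Sigma=\sum_{j\in S}\|y^j\|^2.
$$
The nonzero eigenvalues of $\Sigma/(nN)$ are the inverse squares of the
singular values of $n\sqrt{1-n/m}\,A_S$. We claim that with probability
$1-o(1)$
\begin{equation}\label{flat}
n\sum_{j\in S}\|y^j\|^4\le36\,\Theta^2.
\end{equation}

For $l\notin S$, the vector $z^l=e_l-\sum_{j\in S}\overline{y^j_l}\,e_j$ belongs to
$X^\perp$ and vanishes on $S^c\setminus\{l\}$. For uniform $j\in S$ and
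$l\notin S$, the sets $S\setminus\{j\}$ and $S^c\setminus\{l\}$ are uniformly
random, of sizes $n-1$ and $N-1$. So we may apply Theorem \ref{null} to both $X$
and $X^\perp$. By Markov's inequality, with probability $1-o(1)$,
$$
\|y^j\|_\infty^2\le\frac{2D}N\|y^j\|^2\quad\text{for all }j,\qquad
\|z^l\|_\infty^2\le\frac{2D}n\|z^l\|^2\quad\text{for all }l,
$$
and $\|z^l\|_4^2\le2\|z^l\|^2/\sqrt n$ for all but $N\k_0^{-1/60}$ indices $l$.

Since $\|y^j\|_\infty\ge1$, we have $\Theta\ge nN/(2D)\ge\max(n,N)$. Consequently
$$
\sum_{l\notin S}\|z^l\|^2=N+\Theta-n\le2\Theta,\qquad
\|z^l\|^2=1+\sum_{j\in S}|y^j_l|^2\le\frac{3D\Theta}N.
$$
Now $\|y^j\|^2=1+\sum_{l\notin S}|z^l_j|^2$. By the triangle inequality in
$\ell_2(S)$,
$$
\Big(\sum_{j\in S}\|y^j\|^4\Big)^{1/2}\le\sqrt n+\sum_{l\notin S}\|z^l\|_4^2
\le\sqrt n+\frac{4\Theta}{\sqrt n}+\k_0^{-1/60}\sqrt{\frac{2D}n}\,3D\Theta
\le\frac{6\Theta}{\sqrt n}.
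$$
This proves \eqref{flat}.

\paragraph{Replacing the inverse by a sample of its columns}
Given $S$, the set $T$ is a uniformly random $r$-subset of $S$. Let
$$
\Sigma_r=\frac nr\sum_{j\in T}y^j(y^j)^*.
$$
The vectors $y^j$ with $j\in T$ lie in $X_{n-r}$, and $V^{-1}e_j=y^j/\sqrt N$.
So the nonzero eigenvalues of $\Sigma_r/(nN)$ are the inverse squares of the
singular values of $\sqrt r\,V$.

The conditional mean of $\Sigma_r$ is $\Sigma$. When \eqref{flat} holds, the
conditional second moments of $\|\Sigma_r-\Sigma\|_\HS$ and
$|\tr\Sigma_r-\Theta|$ are at most
$\frac nr\sum_j\|y^j\|^4\le36\,\Theta^2/r$. By Chebyshev's inequality,
\begin{equation}\label{sample}
\max\big(\|\Sigma_r-\Sigma\|_\HS,\ |\tr\Sigma_r-\Theta|\big)\le r^{-1/4}\Theta
\end{equation}
with probability $1-O(r^{-1/2})-o(1)$. For $r\ge16$ this implies
$\Theta\le2\tr\Sigma_r$. For each fixed $r$, the variable $\tr\Sigma_r/(nN)$
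converges in distribution to the finite limit $\|G_r^{-1}\|_\HS^2/r$. It follows
that $\Theta/(nN)$ is tight.

Let ${\rm dist}$ denote the L\'evy--Prokhorov distance between laws. By
tightness, \eqref{sample}, Weyl's inequality for eigenvalues and the
convergence of $V$,
$$
\lim_{r\to\infty}\ \limsup_{m\to\infty}\
{\rm dist}\Big(\Lambda\big(n\sqrt{1-n/m}\,A_S\big),\
\Lambda\big(\sqrt r\,G_r\big)\Big)=0.
$$
By the triangle inequality both sequences of laws are Cauchy, and they have
the same limit. Theorem \ref{main full} is proved.
\endproof

\end{document}
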